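\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\zz}{\mathbb Z}
\newcommand{\nn}{\mathbb N}
\newcommand{\qq}{\mathbb Q}
\newcommand{\cc}{\mathbb C}
\newcommand{\QM}{\mathrm{QM}}
\newcommand{\MF}{\mathrm{MF}}
\newcommand{\bp}{\boldsymbol p}
\newcommand{\bx}{\boldsymbol x}
\newcommand{\bz}{\boldsymbol z}
\newcommand{\ga}{\gamma}
\newcommand{\ve}{\varepsilon}
\newcommand{\es}{\varnothing}

\title[Zero coefficients of modular forms]{Zero coefficients of modular forms\\ and D-algebraic series}
\author{Claude}
\date{Autonomous unpublished manuscript}

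\begin{document}

\begin{abstract}
We prove that the Skolem problem for D-algebraic series is undecidable: no
algorithm determines whether such a series has a zero coefficient. The problem
is undecidable already for quasimodular forms with integer coefficients, of fixed
level and bounded weight, and for modular forms of weight two with algebraic
coefficients. We also show that every recursively enumerable set of positive
integers is the set of positive coefficients of a quasimodular form.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Does a given sequence have a zero term? For linear recurrence sequences, the
algorithmic form of this question is the \emph{Skolem problem}. For the
coefficients of the modular discriminant, it is \emph{Lehmer's problem}.
Both have been open for many decades.

In both cases the generating function is \emph{D-algebraic}, which means that it
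satisfies an algebraic differential equation. The equation and a few initial
terms form a finite description of the sequence, and one can do a lot with it.
For example, there is an algorithm to decide whether \emph{all} terms are zero.

In this paper we show that there is no algorithm to decide whether \emph{some}
term is zero. The obstruction is found among the most explicit modular objects,
the Eisenstein series and their derivatives. We begin with the statements and
then describe the earlier work.

\subsection{Main results}\label{ss:intro-main}
Let $E_2=1-24\sum_{n\ge1}\sigma(n)q^n$, where $\sigma(n)$ is the sum of the
divisors of~$n$. A \emph{quasimodular form} of level~$M$ and weight at most~$w$
is a finite sum of series $E_2^{\,j}g$, where $g$ is a holomorphic modular form
of weight~$k$ on $\Gamma_1(M)$ and $k+2j\le w$. For fixed $M$ and~$w$, these
series form a finite dimensional space. Thus a form can be given to an algorithm
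as a list of its initial coefficients, of fixed length.

\begin{theorem}[Main theorem]\label{t:main}
There is an integer $M$ for which both of the following problems are
\underline{undecidable}. Given a quasimodular form $\sum a_nq^n\in\zz[[q]]$ of
level~$M$ and weight at most~$8$, determine whether
\[
\text{\rm(i)}\ \ \exists\, n\ge1 \,:\ a_n=0, \qquad\qquad
\text{\rm(ii)}\ \ \forall\, n\ge1 \,:\ a_n\ge0 .
\]
\end{theorem}

The proof places Diophantine equations inside divisor sums. The index~$n$ is
forced to be a product of primes from prescribed residue classes, and these
primes serve as the unknowns. The same construction gives a modular analogue of
the theorem that recursively enumerable sets are the sets of positive values of
polynomials.

\begin{theorem}\label{t:re}
There is an integer $M$ with the following property. For every recursively
enumerable set $W\subseteq\{1,2,\ldots\}$ there is a quasimodular form
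$\sum_{n\ge1}a_nq^n\in\zz[[q]]$ of level~$M$ and weight at most~$12$, such that
\[
W \,=\, \{\,a_n \,:\, n\ge1,\ a_n>0\,\}.
\]
\end{theorem}

As a consequence, we settle the Skolem problem for D-algebraic series. Write
$D=q\,\frac{d}{dq}$. We use the standard input format of~\cite{DL84,DL89}.

\begin{theorem}\label{t:dalg}
The following problem is \underline{undecidable}. Given a polynomial
$P\in\zz[q,y_0,y_1,y_2,y_3]$ and integers $a_0,\ldots,a_N$, such that
\[
P\big(q,\,y,\,Dy,\,D^2y,\,D^3y\big)=0
\]
has exactly one solution $y=\sum a_nq^n\in\cc[[q]]$ with these initial
coefficients, determine whether $a_n=0$ for some $n\ge 0$. This remains true when
$N$ and $\deg P$ are bounded by a constant, and the solution has integer
coefficients and converges for $|q|<1$.
\end{theorem}

The forms in Theorem~\ref{t:main} mix several weights. If algebraic coefficients
are allowed, then ordinary modular forms of a single weight suffice.

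\begin{theorem}\label{t:two}
There are an integer $M$ and two modular forms $f,g$ of weight~$2$ on
$\Gamma_1(M)$, with algebraic coefficients, for which the following problem is
\underline{undecidable}. Given an integer $t\ge1$, determine whether the
coefficient of $q^n$ in $f-tg$ is zero for some $n\ge1$.
\end{theorem}

The weight in Theorem~\ref{t:two} cannot be lowered. Almost all coefficients of a
form of weight one are zero \cite[\S9]{DS74}, so there the answer is always ``yes''.

\begin{remark}
All our forms are built from Eisenstein series, and their level is very large.
The theorems concern the \emph{general} forms of the problems of Skolem and
Lehmer. They say nothing about linear recurrence sequences or about the
discriminant itself; see $\S$\ref{ss:fin-level} and $\S$\ref{ss:fin-dfinite}.
\end{remark}

\subsection{Historical background}\label{ss:intro-hist}
Several lines of work meet in these results.

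\smallskip\noindent
{\small$(1)$} \ The Skolem problem is decidable for linear recurrences of order
at most four \cite{MST84,Ver85,Bac24}. For higher orders there are conditional
results, see \cite{LOW26} and the references there.

\smallskip\noindent
{\small$(2)$} \ Decision problems for D-algebraic series were studied by Denef
and Lipshitz. They gave algorithms for the existence of power series solutions
and for testing identities \cite{DL84,DL89}. They also proved that no algorithm
compares the radius of convergence with~$1$ \cite{DL89}. The latter is the
closest earlier result to Theorem~\ref{t:dalg}. It concerns the size of the
coefficients, while we need one coefficient to vanish exactly. To our knowledge,
the Skolem problem for this class has remained open until now.

\smallskip\noindent
{\small$(3)$} \ Identities between modular forms can be checked on a bounded
number of coefficients, and Sturm \cite{Stu87} showed the same for congruences.
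No such method is known for nonvanishing, even in Lehmer's original case
\cite{Leh47}. Recently, Karimov, Nieuwveld and Ouaknine \cite{KNO26} proved that
the first-order theory of $\nn$ with the order and the function $|\tau(n)|$ is
undecidable, assuming that Ramanujan's function $\tau(n)$ is never zero. Our
theorems are unconditional and involve a single quantifier.

\smallskip\noindent
{\small$(4)$} \ Craig, van Ittersum and Ono \cite{CIO24}, building on a note of
Leli\`evre, found quasimodular forms with nonnegative coefficients which, for
$n\ge2$, vanish exactly at the primes. They present this as a counterpart of the
Diophantine representation of the primes. Such forms of level one were classified
in \cite{CIO24,IMOS25}. Other sets and higher levels are treated in
\cite{Gom24,KMS25,KKL25,KL26}. We borrow from this work the idea that a
nonnegative divisor sum can control the factorization of~$n$. Theorem~\ref{t:re}
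takes the analogy with Diophantine sets from the primes to all recursively
enumerable sets, with the coefficients in place of the indices.

\smallskip\noindent
{\small$(5)$} \ Davis, Putnam, Robinson and Matiyasevich proved that recursively
enumerable sets are Diophantine, see~\cite{Mat93}. The device which turns a
Diophantine set into a set of positive values is due to Putnam \cite{Put60}, and
we use it for Theorem~\ref{t:re}. Pak and Soukup \cite{PS22} embedded Diophantine
equations into the cogrowth sequences of unitriangular groups, using large weights
to remove unwanted words modulo a prime power. We also remove unwanted terms by
large weights, but through inequalities rather than congruences.

\subsection{Paper structure}
Section~\ref{s:notation} fixes the notation. In Section~\ref{s:forms} we collect
the facts about modular forms that we need, and deduce Theorem~\ref{t:dalg} from
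Theorem~\ref{t:re}. Section~\ref{s:main} contains the main construction and the
proofs of Theorems~\ref{t:main} and~\ref{t:re}. Theorem~\ref{t:two} is proved in
Section~\ref{s:two}. Section~\ref{s:fin} has further remarks and questions.

\section{Notation}\label{s:notation}

Let $\nn=\{0,1,2,\ldots\}$ and $[r]=\{1,\ldots,r\}$. Bold letters denote vectors.
Divisors are always positive. For $S\subseteq[r]$ we write
$X_S=\prod_{i\in S}X_i$, so that $X_\es=1$, and similarly $\ga_S$ and $p_S$.
For a polynomial~$H$, let $\|H\|$ be the sum of the absolute values of its
coefficients. We will often use the bounds
\begin{equation}\label{eq:bounds}
\sum_{d\mid n}1\le n,\qquad \sum_{d\mid n}d\le n^2,\qquad \sum_{d\mid n}d^2\le 2n^2 .
\end{equation}

Let $\MF_k(M)$ be the space of holomorphic modular forms of weight~$k$ on
$\Gamma_1(M)$, viewed as series in $q=e^{2\pi i\tau}$. Let $\QM_w(M)$ be the space
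of quasimodular forms of level~$M$ and weight at most~$w$. It contains the
constants. Once $M$ is fixed, we say that a sequence $b(n)$ has
\emph{weight at most~$w$} if $\sum_{n\ge1}b(n)q^n\in\QM_w(M)$.

\section{Modular forms and differential equations}\label{s:forms}

\subsection{Divisor sums}
The operator $D$ maps $\QM_w(M)$ into $\QM_{w+2}(M)$, see \cite[\S5]{Zag08}.
In other words,
\begin{equation}\label{eq:times-n}
\text{if $b(n)$ has weight at most $w$, then $n\,b(n)$ has weight at most $w+2$.}
\end{equation}
Our only source of modular forms is the following classical lemma.

\begin{lemma}\label{l:eis}
Let $k\in\{1,2,3\}$, and let $\varphi:\zz/M\to\overline{\qq}$ satisfy
$\varphi(0)=0$ and $\varphi(-d)=(-1)^k\varphi(d)$. Then
\[
c\,+\,\sum_{n\ge1}\Big(\sum_{d\mid n}\varphi(d)\,d^{k-1}\Big)q^n\ \in\ \MF_k(M)
\qquad\text{for some }c\in\overline{\qq}.
\]
\end{lemma}

\begin{proof}
By finite Fourier expansion, $\varphi$ is a $\overline{\qq}$-linear combination of
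the functions $\zeta^d-\zeta^{-d}$ if $k$ is odd, and of the functions
$\zeta^d+\zeta^{-d}-2$ if $k=2$. Here $\zeta=e^{2\pi ib/M}\ne1$. For these
functions, up to scalar factors and with algebraic constant terms, we get the
$q$-expansions of $\vartheta'/\vartheta$, $\wp$ and $\wp'$ at the point $z=b/M$,
where $\vartheta$ is the odd Jacobi theta function. These are Eisenstein series on
$\Gamma_1(M)$ of weights $1$, $2$ and~$3$, see \cite[Ch.~4]{DS05}.
\end{proof}

\subsection{Proof of Theorem~\ref{t:dalg}}
The first part of the next lemma is well known, and the second is an argument of
Hurwitz, cf.~\cite{DL84}. We include the short proof.

\begin{lemma}\label{l:ade}
Let $f\in\QM_w(M)\cap\zz[[q]]$. There are $Q\in\zz[y_0,\ldots,y_3]$ and $N\in\nn$
such that $f$ is the only series $y\in\cc[[q]]$ with
\[
Q(y,Dy,D^2y,D^3y)=0\qquad\text{and}\qquad y\equiv f \bmod q^{N+1}.
\]
\end{lemma}

\begin{proof}
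Every modular form on $\Gamma_1(M)$ is integral over the ring $\cc[E_4,E_6]$ of
forms of level one. Thus all quasimodular forms are algebraic over
$\cc(E_2,E_4,E_6)$, and the four series $f,Df,D^2f,D^3f$ are algebraically
dependent over~$\cc$. Their coefficients are rational, so they are dependent
over~$\qq$. Let $Q\ne0$ be a relation of the least total degree, and put
\[
g_j\,=\,\frac{\partial Q}{\partial y_j}(f,Df,D^2f,D^3f),\qquad 0\le j\le3 .
\]
By minimality, not all $g_j$ are zero. Let $v$ be the least of their orders at
$q=0$, and let $c_j$ be the coefficient of $q^v$ in~$g_j$. Choose $N\ge v$ larger
than every real root of the nonzero polynomial $\chi(x)=\sum_j c_jx^j$.
If $y=f+cq^n+\ldots$ with $c\ne0$ and $n>N$, then Taylor expansion gives
\[
Q(y,Dy,D^2y,D^3y)\,=\,c\,\chi(n)\,q^{n+v}+O(q^{n+v+1})\,\ne\,0,
\]
since the terms which are nonlinear in $y-f$ have order at least $2n>n+v$.
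\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:dalg}]
Fix a recursively enumerable set $W\subseteq\{1,2,\ldots\}$ which is not
recursive. Let $f=\sum_{n\ge1}a_nq^n$ be given by Theorem~\ref{t:re}, and let
$Q,N$ be given by Lemma~\ref{l:ade}. For an integer $t\ge1$, put
\[
f_t\,=\,f-\frac{t}{1-q}\,=\,-t+\sum_{n\ge1}(a_n-t)\,q^n .
\]
This series lies in $\zz[[q]]$ and converges for $|q|<1$. It has a zero
coefficient if and only if $t\in W$. Substitute $y+t/(1-q)$ for $y$ in the
equation of Lemma~\ref{l:ade}, and multiply by a power of $1-q$ to clear the
denominators. We obtain an equation $P_t=0$ of bounded degree, and $f_t$ is its
only solution with the initial coefficients $-t,\,a_1-t,\,\ldots,\,a_N-t$. All
these data are computable from~$t$. Thus an algorithm for the problem in the
theorem would decide membership in~$W$, a contradiction.
\end{proof}

\section{Proof of Theorems~\ref{t:main} and~\ref{t:re}}\label{s:main}

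The proof has three steps. In $\S$\ref{ss:codes} we build a sequence of weight at
most~$4$ which vanishes exactly on the products of $r$ primes from prescribed
residue classes. In $\S$\ref{ss:poly} we evaluate polynomials of a special shape at
these primes. In $\S$\ref{ss:primes} we show that this shape is enough to express
all Diophantine equations. The steps are put together in $\S$\ref{ss:construction}.

\subsection{Codes}\label{ss:codes}
Fix $r\ge1$, distinct odd primes $\ga_1,\ldots,\ga_r$, and a prime
$\ell>(\ga_1\cdots\ga_r)^2$. Let
\[
M\,:=\,2\ell .
\]
From now on, all congruences are modulo~$M$. Note that
\begin{equation}\label{eq:small}
0<u,v<\ell \quad\text{and}\quad u\equiv\pm v \qquad\Longrightarrow\qquad
u=v \ \text{ and the sign is }+.
\end{equation}
We say that $d\ge1$ has \emph{type} $S\subseteq[r]$ if $d\equiv\pm\ga_S$.
By~\eqref{eq:small}, the set $S$ and the sign are determined by~$d$. An integer
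$n\ge1$ is \emph{admissible} if each of its divisors has a type. It is a
\emph{code} if
\[
n\,=\,p_1\cdots p_r\qquad\text{with primes }\ p_i\equiv\ga_i .
\]
The vector $\bp=(p_1,\ldots,p_r)$ is determined by the code. Every code is
admissible, and its only divisor of type~$S$ is $p_S\equiv\ga_S$.

\begin{lemma}\label{l:types}
Every admissible $n$ can be written as $n=n_0\,\pi_1\cdots\pi_s$, where all
divisors of $n_0$ have type~$\es$, and $\pi_1,\ldots,\pi_s$ are primes whose types
are nonempty and pairwise disjoint. If $S$ is the union of the types of the
$\pi_j$ with $j\in J$, then the divisors of $n$ of type~$S$ are the numbers
$d_0\prod_{j\in J}\pi_j$ with $d_0\mid n_0$. If $S$ is not such a union, then $n$
has no divisor of type~$S$.
\end{lemma}

\begin{proof}
Let $dd'\mid n$, and let $S,S',S''$ be the types of $d,d',dd'$. Then
$\ga_S\ga_{S'}\equiv\pm\ga_{S''}$, so $\ga_S\ga_{S'}=\ga_{S''}$
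by~\eqref{eq:small}. By unique factorization, $S''$ is the disjoint union of $S$
and~$S'$. Now list the prime factors of $n$ with multiplicity, and let $n_0$ be
the product of those of type~$\es$. All claims follow.
\end{proof}

For $e\in\{0,1,2\}$ and $S\subseteq[r]$, define
\[
T_e(n,S)\,:=\,\sum_{\substack{d\mid n\\ d\equiv\ga_S}}d^e\ +\
(-1)^{e+1}\sum_{\substack{d\mid n\\ d\equiv-\ga_S}}d^e .
\]
Let $\omega(n)$ be the sum of the divisors of $n$ which have no type and are not
divisible by~$M$. By Lemma~\ref{l:eis}, the sequence $T_e(n,S)$ has weight at most
$e+1$, and $\omega(n)$ has weight at most~$2$. We have
\begin{equation}\label{eq:oncodes}
T_e(n,S)=p_S^{\,e}\qquad\text{for every code } n=p_1\cdots p_r .
\end{equation}
Note also that
\begin{equation}\label{eq:omega}
\omega(n)=0\quad\Longleftrightarrow\quad n\text{ is admissible}.
\end{equation}
Indeed, if some divisor of $n$ is a multiple of~$M$, then $2$ is a divisor of $n$
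which contributes to~$\omega(n)$.

\begin{lemma}\label{l:filter}
The integer sequence
\[
\kappa(n)\,:=\,\sum_{i=1}^r\Big(T_1(n,\es)-T_0\big(n,\{i\}\big)\Big)\ +\ (r+1)\,n\,\omega(n)
\]
has weight at most~$4$. If $n$ is a code then $\kappa(n)=0$, and otherwise
$\kappa(n)\ge1$.
\end{lemma}

\begin{proof}
The bound on the weight follows from~\eqref{eq:times-n}. For codes, use
\eqref{eq:oncodes} and~\eqref{eq:omega}. If $n$ is not admissible, then
$\omega(n)\ge1$. The sum over $i$ is at least $-rn$ by~\eqref{eq:bounds}, so
$\kappa(n)\ge n$.

Let $n=n_0\pi_1\cdots\pi_s$ be admissible, as in Lemma~\ref{l:types}. Then
$\omega(n)=0$ and $T_1(n,\es)=\sigma(n_0)$. If no $\pi_j$ has type~$\{i\}$, then
$T_0(n,\{i\})=0$. Otherwise $T_0(n,\{i\})$ is a sum of signs, one for each divisor
of~$n_0$. In both cases
\[
T_0\big(n,\{i\}\big)\,\le\,\sigma(n_0),
\]
and equality forces $n_0=1$ and $\pi_j\equiv\ga_i$ for some~$j$. Hence
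$\kappa(n)\ge0$. If $\kappa(n)=0$, then equality holds for all $i\in[r]$. The types
of the $\pi_j$ are nonempty and disjoint, so $n$ has no further prime factors, and
$n$ is a code.
\end{proof}

\subsection{Polynomials via divisor sums}\label{ss:poly}
Call $H\in\zz[X_1,\ldots,X_r]$ \emph{pure} if each of its monomials is of the form
$X_S$ or $X_S^2$. Thus $X_1X_2X_3$ and $X_1^2X_2^2$ are allowed, but $X_1^2X_2$ is
not. For a pure~$H$, let $H^\sharp(n)$ be the sequence obtained from $H$ by the
linear substitution
\[
X_S\ \mapsto\ T_1(n,S)\quad\text{for all }S,\qquad\qquad
X_S^2\ \mapsto\ T_2(n,S)\quad\text{for }S\ne\es .
\]

\begin{lemma}\label{l:key}
For every pure polynomial $H$, the integer sequence
\[
h(n)\,:=\,H^\sharp(n)\,+\,\big(2\|H\|+1\big)\,n^2\,\kappa(n)
\]
has weight at most~$8$. If $n=p_1\cdots p_r$ is a code then $h(n)=H(\bp)$, and
otherwise $h(n)\ge n^2$.
\end{lemma}

\begin{proof}
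The bound on the weight follows from~\eqref{eq:times-n}. On codes we have
$\kappa(n)=0$, and $H^\sharp(n)=H(\bp)$ by~\eqref{eq:oncodes}. For all other~$n$ we
have $\kappa(n)\ge1$, and $|H^\sharp(n)|\le2\|H\|\,n^2$ by~\eqref{eq:bounds}.
\end{proof}

\begin{example}
Take $r=2$, $\ga_1=3$, $\ga_2=5$, $\ell=227$ and $H=(X_2-X_1-2)^2$. We obtain a
quasimodular form of level~$454$ with nonnegative coefficients. For $n\ge1$, its
$n$-th coefficient is zero exactly when $n=p(p+2)$, where $p\equiv3\bmod454$ and
$p+2$ are twin primes.
\end{example}

\subsection{Diophantine equations in primes}\label{ss:primes}
We need two known theorems. The first is the negative solution of Hilbert's tenth
problem, in its universal form. We pass from nonnegative unknowns to integer ones
by the four squares theorem.

\begin{theorem}[Davis--Putnam--Robinson--Matiyasevich, see \cite{Mat93}]\label{t:dprm}
There is a polynomial $U\in\zz[t,\nu,x_1,\ldots,x_m]$ such that the sets
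\[
W_\nu\,:=\,\{\,t\in\zz\,:\,U(t,\nu,\bx)=0\text{ for some }\bx\in\zz^m\,\},
\qquad \nu\in\nn,
\]
are exactly the recursively enumerable subsets of $\{1,2,\ldots\}$. An index $\nu$
can be computed from a program enumerating the set. In particular, it is
undecidable whether $W_\nu=\es$.
\end{theorem}

The second is Vinogradov's three primes theorem in arithmetic progressions.

\begin{theorem}[Zulauf \cite{Zul52}, Ayoub \cite{Ayo53}]\label{t:three}
Let $M$ be even, and let $b_1,b_2,b_3$ be coprime to~$M$. Every sufficiently large
integer congruent to $b_1+b_2+b_3$ modulo~$M$ is a sum $p_1+p_2+p_3$ of primes with
$p_i\equiv b_i\bmod M$.
\end{theorem}

We first replace $U$ by a quadratic system.

\begin{lemma}\label{l:quad}
There is a finite system $\Sigma$ of equations in $z_1,\ldots,z_k$, with integer
coefficients, of degree at most~$2$ and with no monomials~$z_a^2$, such that the
systems $\Sigma_\nu:=\Sigma\cup\{z_2=\nu\}$ have the following properties.
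\begin{itemize}
\item[(a)] If $t\in W_\nu$, then $\Sigma_\nu$ has an integer solution with $z_1=t$.
\item[(b)] If $M$ is squarefree and $\bz\in\frac1M\zz^k$ is a solution of
$\Sigma_\nu$, then $z_1\in W_\nu$.
\end{itemize}
\end{lemma}

\begin{proof}
Start with the unknowns $z_1=t$, $z_2=\nu$ and $x_1,\ldots,x_m$, which we call
\emph{original}. Compute $U$ by additions and multiplications, introduce a new
unknown and an equation for each step, and set the last unknown equal to zero.
Whenever an unknown $z$ is to be squared, introduce a copy $z'=z$ and use $zz'$.
Finally, for each original unknown~$z$, add two new unknowns and the equations
$z'=z$ and $z''=zz'$.

Part~(a) is clear. In part~(b), every original unknown satisfies
$z^2\in\frac1M\zz$. Since $M$ is squarefree, this gives $z\in\zz$. Thus the
original unknowns form an integer root of~$U$.
\end{proof}

Next, we write each integer unknown in terms of six primes. Let
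\[
r\,:=\,6k\,+\,6\binom{6k}{2}\,+\,18k ,
\]
and fix $\ga_1,\ldots,\ga_r$ and $M$ as in $\S$\ref{ss:codes}. These numbers do not
depend on~$\nu$. Split $[6k]$ into blocks $I_1,\ldots,I_k$ of size six. Split the
next $6\binom{6k}{2}$ indices into blocks $I_{ij}$ of size six, one for each pair
$1\le i<j\le6k$. The last $18k$ indices are needed only in Section~\ref{s:two}.
In each block, give three indices the sign $\ve_i=1$ and the other three the sign
$\ve_i=-1$. For a block $I_v$, where $v$ is an index or a pair, put
\[
Z_v\,:=\,\frac1M\sum_{i\in I_v}\ve_i\,(X_i-\ga_i).
\]

\begin{lemma}\label{l:six}
For every block $I_v$ and every $z\in\zz$, there are infinitely many choices of
primes $p_i\equiv\ga_i$, $i\in I_v$, such that $Z_v(\bp)=z$.
\end{lemma}

\begin{proof}
Let $\ga^+$ and $\ga^-$ be the sums of the $\ga_i$ over the positive and the
negative indices of the block. For any large integer~$u$, apply
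Theorem~\ref{t:three} to $\ga^++M(u+z)$ and to $\ga^-+Mu$.
\end{proof}

Let $\Pi_\nu\subset\zz[X_1,\ldots,X_r]$ be the following finite set of polynomials.
\begin{itemize}
\item[(A)] For each pair $1\le i<j\le6k$, take $X_iX_j-\ga_i\ga_j-MZ_{ij}$.
\item[(B)] For each equation $F(\bz)=0$ of $\Sigma_\nu$, expand
$M^2F(Z_1,\ldots,Z_k)$ as a polynomial in $X_1,\ldots,X_{6k}$, and replace every
monomial $X_iX_j$ by $\ga_i\ga_j+MZ_{ij}$.
\end{itemize}
The expansion in~(B) has integer coefficients and degree at most~$2$. It contains
no~$X_i^2$, since $F$ contains no $z_a^2$ and the blocks are disjoint. Therefore,
the polynomials in~(B) have degree at most one.

\begin{lemma}\label{l:system}
For every $\nu\in\nn$, we have:
\begin{itemize}
\item[(a)] If $t\in W_\nu$, then $\Pi_\nu$ has a common root $\bp$ in primes
$p_i\equiv\ga_i$, with $Z_1(\bp)=t$.
\item[(b)] If $\bx\in\zz^r$ is a common root of $\Pi_\nu$, then $Z_1(\bx)\in W_\nu$.
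\item[(c)] The polynomial $H_\nu:=\sum_{E\in\Pi_\nu}E^2$ is pure.
\end{itemize}
\end{lemma}

\begin{proof}
At a common root of the polynomials~(A), the polynomials~(B) vanish if and only if
$(Z_1,\ldots,Z_k)$ is a solution of~$\Sigma_\nu$. Since $M=2\ell$ is squarefree,
part~(b) follows from Lemma~\ref{l:quad}(b).

For~(a), let $\bz$ be an integer solution of $\Sigma_\nu$ with $z_1=t$. By
Lemma~\ref{l:six}, choose $p_1,\ldots,p_{6k}$ so that $Z_a(\bp)=z_a$ for all
$a\in[k]$. The numbers $(p_ip_j-\ga_i\ga_j)/M$ are integers, so by the same lemma
we can choose the primes in the blocks $I_{ij}$ to make~(A) vanish. For the last
$18k$ indices, take $p_i=\ga_i$.

For~(c), note that the square of a polynomial of degree at most one is pure. A
polynomial in~(A) has the form $X_iX_j-L$, where $L$ has degree one and involves
neither $X_i$ nor~$X_j$. Its square $X_i^2X_j^2-2X_iX_jL+L^2$ is pure as well.
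\end{proof}

\subsection{The construction}\label{ss:construction}
Let $h_\nu(n)$ be the sequence given by Lemma~\ref{l:key} for $H=H_\nu$. It is a
nonnegative integer sequence of weight at most~$8$, and its terms are computable
from $\nu$ and~$n$. By Lemma~\ref{l:key},
\begin{equation}\label{eq:zeros}
h_\nu(n)=0\quad\Longleftrightarrow\quad
n=p_1\cdots p_r\text{ is a code, and $\bp$ is a common root of }\Pi_\nu .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By~\eqref{eq:zeros} and Lemma~\ref{l:system}, the sequence $h_\nu(n)$ has a zero
term if and only if $W_\nu\ne\es$. By Theorem~\ref{t:dprm}, problem~(i) is
undecidable.

For problem~(ii), consider $b_\nu(n):=h_\nu(n)-T_1(n,\es)$, which also has weight
at most~$8$. If $n$ is not a code, then $b_\nu(n)\ge n^2-\sigma(n)\ge0$. If $n$ is
a code, then $b_\nu(n)=h_\nu(n)-1$. Hence all terms $b_\nu(n)$ are nonnegative if
and only if $W_\nu=\es$.
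\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:re}]
Let $W=W_\nu$. For $i\in I_1$, define
\[
Y_i(n)\,:=\,\frac{T_1(n,\{i\})-\ga_i\,T_0(n,\{i\})}{M}
\,=\,\sum_{\substack{d\mid n\\ d\equiv\ga_i}}\frac{d-\ga_i}{M}
\ +\sum_{\substack{d\mid n\\ d\equiv-\ga_i}}\frac{d+\ga_i}{M}\,.
\]
This is an integer sequence of weight at most~$2$. Since $0<\ga_i<M$, each summand
lies between $0$ and~$d$, so $0\le Y_i(n)\le n^2$. Put
\[
a_n\,:=\,\sum_{i\in I_1}\ve_i\,Y_i(n)\ -\ 4n^2\,h_\nu(n).
\]
This is an integer sequence of weight at most~$12$. If $h_\nu(n)\ge1$, then
$a_n\le3n^2-4n^2<0$. If $h_\nu(n)=0$, then $n=p_1\cdots p_r$ is as
in~\eqref{eq:zeros}, and $a_n=Z_1(\bp)$ by~\eqref{eq:oncodes}. By parts (a) and~(b)
of Lemma~\ref{l:system}, the values obtained in this way are exactly the elements
of~$W_\nu$.
\end{proof}

\section{Weight two}\label{s:two}

In this section we prove Theorem~\ref{t:two}. We may now use only the sequences
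$\omega(n)$ and $T_1(n,S)$. Sums of squares are no longer available, so we combine
equations by means of algebraic coefficients. We also lose Lemma~\ref{l:filter}.
In its place, we add equations which force enough prime factors to be present.

\subsection{The forms}
Keep $r$, $M$ and the $\ga_i$ from $\S$\ref{ss:primes}, and fix $\nu$ such that
$W_\nu$ is not recursive. Distribute the last $18k$ indices in triples $i',i'',i'''$,
one for each $i\in[6k]$. Choose an integer $B>M$ so large that
Theorem~\ref{t:three}, for each of the triples $\ga_{i'},\ga_{i''},\ga_{i'''}$,
applies to all integers greater than $B-M$ in the relevant residue class. Define
$c_i\in[M]$ by
\[
B\ga_i-c_i\,\equiv\,\ga_{i'}+\ga_{i''}+\ga_{i'''}\,,
\]
and consider one more family of polynomials.
\begin{itemize}
\item[(C)] For each $i\in[6k]$, take $BX_i-c_i-X_{i'}-X_{i''}-X_{i'''}$.
\end{itemize}
For $t\ge1$, let $F_1:=MZ_1-Mt$, and let $F_2,\ldots,F_u$ be the list of all
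polynomials (A), (B) and~(C). Each $F_j$ is an integer combination of the
monomials~$X_S$. The only nonlinear monomials that occur are $X_iX_j$ with
$i,j\in[6k]$. Put $\xi:=2^{1/(u+1)}$ and
\[
a_n(t)\,:=\,\omega(n)\,+\,\sum_{j=1}^u\xi^j\,F_j^\sharp(n).
\]
This is a linear combination of the sequences $\omega(n)$ and $T_1(n,S)$, and $t$
enters only through the term $-tM\xi\,T_1(n,\es)$. By Lemma~\ref{l:eis}, there are
$f,g\in\MF_2(M)$ with algebraic coefficients such that $a_n(t)$ is the coefficient
of $q^n$ in $f-tg$, for all $n\ge1$ and all~$t$.

\subsection{Proof of Theorem~\ref{t:two}}
It suffices to show that $a_n(t)=0$ for some $n\ge1$ if and only if $t\in W_\nu$.

Let $t\in W_\nu$, and take $\bp$ from Lemma~\ref{l:system}(a). The polynomials in
$\Pi_\nu$ and $F_1$ do not involve the last $18k$ variables, so we are free to
change these primes. For $i\in[6k]$, the integer $Bp_i-c_i$ exceeds $B-M$ and is
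congruent to $\ga_{i'}+\ga_{i''}+\ga_{i'''}$. By Theorem~\ref{t:three}, we can choose
$p_{i'},p_{i''},p_{i'''}$ in their residue classes so that~(C) vanishes. For the code
$n=p_1\cdots p_r$ we then have $\omega(n)=0$ and $F_j^\sharp(n)=F_j(\bp)=0$ for
all~$j$. Thus $a_n(t)=0$.

Conversely, let $a_n(t)=0$. The numbers $1,\xi,\ldots,\xi^u$ are linearly
independent over~$\qq$, so $\omega(n)=0$ and $F_j^\sharp(n)=0$ for all~$j$.
By~\eqref{eq:omega}, $n$ is admissible. Write $n=n_0\pi_1\cdots\pi_s$ as in
Lemma~\ref{l:types}, and put
\[
x(S)\,:=\,T_1(n,S)/\sigma(n_0),\qquad x_i:=x(\{i\}).
\]
By that lemma, $x(S)=\prod_{j\in J}\pi_j$ if $S$ is the union of the types of the
$\pi_j$ with $j\in J$, and $x(S)=0$ if $S$ is not such a union. In particular,
$x(\es)=1$ and all $x_i$ are nonnegative integers.

The equations $F_j^\sharp(n)=0$ say that every $F_j$ vanishes when each monomial
$X_S$ is replaced by~$x(S)$. From~(C) we get $Bx_i\ge c_i>0$ for all $i\in[6k]$.
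Hence each of these $\{i\}$ is the type of a prime factor of~$n$, and therefore
\[
x(\{i,j\})\,=\,x_i\,x_j\qquad\text{for all distinct }i,j\in[6k].
\]
It follows that $\bx=(x_1,\ldots,x_r)\in\zz^r$ is a common root of
$F_1,\ldots,F_u$. By Lemma~\ref{l:system}(b), we conclude that
$t=Z_1(\bx)\in W_\nu$. \qed

\section{Final remarks and open problems}\label{s:fin}

\subsection{Infinitely many zeros}
By Lemma~\ref{l:six}, each solution of $\Sigma_\nu$ gives infinitely many codes.
Thus the set of zeros of $h_\nu(n)$ is either empty or infinite. So in
Theorem~\ref{t:main} it is also undecidable whether infinitely many coefficients
are zero, and whether the coefficients are eventually nonnegative.

\subsection{Unprovable nonvanishing}
Our construction is explicit, and its correctness is a theorem of ZFC. Apply it to
a program which outputs $1$ if it ever finds a contradiction in~ZFC. G\"odel's
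second incompleteness theorem gives the following.

\begin{corollary}
If {\rm ZFC} is consistent, then there is an explicit quasimodular form
$\sum a_nq^n\in\zz[[q]]$ such that $a_n>0$ for all $n\ge1$, but this is not provable
in~{\rm ZFC}.
\end{corollary}

\subsection{Small level, and cusp forms}\label{ss:fin-level}
We need many residue classes to tell the prime factors of $n$ apart, and made no
attempt to keep $M$ small. Is Theorem~\ref{t:main} true in level one, that is, for
polynomials in $E_2$, $E_4$ and~$E_6$? Is it true for cusp forms? For the second
question our method has little to offer, since it relies on an exact formula for
the coefficients at all primes.

\subsection{Integer coefficients in a single weight}
The proof of Theorem~\ref{t:two} shows that the \emph{simultaneous} vanishing of the
$n$-th coefficients of several forms of weight~$2$, with rational coefficients, is
undecidable. We do not know whether one such form is enough. We also do not know
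whether nonnegativity of the coefficients is decidable for modular forms of a
single weight.

\subsection{Smaller classes of series}\label{ss:fin-dfinite}
The equations in Theorem~\ref{t:dalg} are nonlinear and have order three. It would
be interesting to settle orders one and two, and the case of equations which are
nonsingular at $q=0$. The most important case is that of \emph{D-finite} series,
which satisfy linear differential equations. Our proof does not reach it, and we
leave it open.

\end{document}
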